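\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\SA}{\mathbf{A}}
\newcommand{\SB}{\mathbf{B}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Explicit reciprocity and Fermat's equation]{Explicit Reciprocity and a Polylogarithmic Bound for the First Case of Fermat's Equation over Totally Ramified Fields}
\author{Claude}
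\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using Kummer's explicit formula for the Hilbert symbol, we prove that the first case of Fermat's equation of exponent $p$ has no solution over $\Q(\zeta_p)$ for all but $O((\log X)^9)$ primes $p\leq X$. The same holds simultaneously over all number fields of degree prime to $p$ in which $p$ is totally ramified. Every possible exception satisfies Wieferich's congruence to all bases up to $c(\log p)^{1/4}$. Both results come from a rank theorem, valid at all levels, for linear systems satisfied by the finite logarithm.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $p\geq5$ be a prime, $\zeta=\zeta_p$ a primitive $p$th root of unity, and $(\,,)_p$ the Hilbert symbol of order $p$ of $\Q_p(\zeta)$. The oldest explicit reciprocity law for this symbol is Kummer's (cf. \cite{Hasse}, \cite{Vostokov} \S8.1). For polynomials $g,h\in\Z_p[z]$ with $g(1)=h(1)=1$ it reads
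\begin{equation}\label{Kummer}
(g(\zeta),h(\zeta))_p=\zeta^{\pm\sum_{i=1}^{p-1}(-1)^i\ell_i(g)\ell_{p-i}(h)},
\quad\text{where}\quad
\ell_i(g)=\frac{d^i}{dX^i}\log g(e^X)\Big|_{X=0}.
\end{equation}
The sign depends only on the normalization of the symbol. Logarithmic differentiation has remained the basic tool of the subject, from Iwasawa's formulas \cite{Iwasawa} to those of Fl\'orez \cite{Florez} for higher local fields.

The classical Diophantine application of such formulas is to the equation
\begin{equation}\label{Fermat}
x^p+y^p+z^p=0
\end{equation}
in the \emph{first case}, that is, with $x,y,z$ units at all the primes above $p$. Over $\Q$ the equation was settled by Wiles \cite{Wiles}. Over $\Q(\zeta_p)$, the field in which Kummer and Hilbert studied it, even the first case is open. In this paper we show that it can fail for at most $O((\log X)^9)$ primes $p\leq X$.

The first case over $\Q(\zeta_p)$ is classical for regular primes. Kolyvagin \cite{Kolyvagin} extended the criteria of Kummer, Mirimanoff and Vandiver to this field, and deduced that the first case holds there if $2^{p-1}\not\equiv1\pmod{p^2}$. Bachmann \cite{Bachmann}, adapting a method of Matsusaka, recently proved that there are infinitely many such primes. By \cite{Ogarko} their lower density exceeds $1/3$.

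Our approach goes back to Frobenius and Pollaczek (cf. \cite{Ribenboim}). They converted Kummer's congruences into linear equations depending on a parameter $t$, in order to obtain Wieferich's congruence to further bases. Granville and Monagan \cite{GM} reached all prime bases up to $89$ in this way, by computing determinants one level at a time, and proposed a conjecture on the ranks at all levels. The idea that a rank statement in characteristic zero would give all bases up to a power of $\log p$, and so a very thin set of exceptions, belongs to this line of work. So does the use of an absolute value at which $t$ is small. The difficulty lies with the algebraic units $t$ whose conjugates are all near the unit circle. We do not prove the conjecture of \cite{GM}. Instead, we derive larger systems from \eqref{Kummer} and prove the rank statement for these.

\subsection{Description of the results}
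Call a number field $F$ \emph{$p$-admissible} if $p$ is totally ramified in $F$ and $p\nmid[F:\Q]$. Examples are $\Q(\zeta_p)$, its subfields, and all fields defined by $p$-Eisenstein polynomials of degree prime to $p$. Call $p$ \emph{exceptional} if \eqref{Fermat} has a solution in the first case over at least one $p$-admissible field. The main result is the following (cf. Theorem \ref{main} and Corollary \ref{bases}).

\begin{theorem*}
The number of exceptional primes $p\leq X$ is $O((\log X)^9)$. Moreover, there is a constant $c>0$ such that every exceptional prime satisfies
\[
b^{p-1}\equiv1\pmod{p^2}\quad\text{for all integers }1\leq b\leq c(\log p)^{1/4}.
\]
All the constants are absolute and effectively computable.
\end{theorem*}

No hypothesis on class numbers or modularity is made, and the degree of $F$ is unbounded. Neither condition in the definition of admissibility can be dropped (cf. Remark \ref{sharp}). We do not prove that the set of exceptional primes is finite, and we do not treat the second case.

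By \eqref{Kummer}, a solution of \eqref{Fermat} produces an element $t\in\Fp$ whose orbit
\[
\Or(t)=\Big\{t,\ \frac1t,\ 1-t,\ \frac1{1-t},\ \frac{t}{t-1},\ \frac{t-1}{t}\Big\}
\]
satisfies the Kummer--Mirimanoff congruences. We turn these into two sequences of homogeneous linear systems $\SA_n(t)$ and $\SB_n(t)$, defined independently of $p$. Their unknowns are Fourier coefficients of a finite logarithm, on the $n$th roots of $t$ and of $1$ respectively. As long as these systems have only the zero solution, the Fermat quotients of small integers must vanish. The central point is the following statement (cf. Theorem \ref{rank}):
\begin{center}
\emph{if $t\in\Qb\setminus\{0,1\}$ and $t^2-t+1\neq0$, then for every $n\geq2$\\ the systems $\SA_n(t)$ and $\SB_n(t)$ have only the zero solution.}
\end{center}
To prove it we use the congruences that mix different elements of $\Or(t)$, and the fact that even levels can be reached twice as early as odd ones. We also show that no Fekete polynomial vanishes on the whole of $\Or(t)$ (cf. Proposition \ref{Fekete}).

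The paper is organized as follows. In Section \ref{S2} we derive the congruences and exclude the case $t^2-t+1=0$. In Section \ref{S3} we construct the linear systems, and in Section \ref{S4} we prove the rank theorem. Finally, in Section \ref{S5} we reduce modulo $p$ and deduce the main result.

\subsection{Notation}
The Bernoulli numbers are defined by $X/(e^X-1)=\sum B_jX^j/j!$. For $p\nmid b$ we write $q_p(b)=(b^{p-1}-1)/p$. We let $\theta=z\,d/dz$, and for $s\neq0$ we put
\[
H_s(z)=\frac1{1-sz},\qquad
\tilde H_s=H_s-H_s(1)\ \ (s\neq1),\qquad \tilde H_1=H_1 .
\]
For $s\neq0,1$ and $i\geq1$ let $\gamma_i(s)=\theta^{i-1}(1-H_s)(1)$. In characteristic zero this is the $i$th derivative of $\log(1-se^X)$ at $X=0$. For $s\in\Fp$ we have $H_s=\sum_{j=0}^{p-1}s^jz^j/(1-sz^p)$, and hence
\begin{equation}\label{gamma}
\gamma_i(s)=-\frac1{1-s}\sum_{j=1}^{p-1}j^{i-1}s^j\quad(i\geq2),\qquad\gamma_p(s)=0 .
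\end{equation}
Note that $\Or(s)=\Or(t)$ for every $s\in\Or(t)$.

\section{Logarithmic derivatives and the Kummer--Mirimanoff congruences}\label{S2}

\subsection{The congruences}
\begin{defin}
An element $t\in\Fp\setminus\{0,1\}$ is a \emph{Kummer--Mirimanoff solution} if, for all $s,s'\in\Or(t)$,
\begin{align}
\gamma_i(s)B_{p-i}&=0\qquad(2\leq i\leq p-1),\label{K}\\
\gamma_i(s)\gamma_{p-i}(s')&=0\qquad(1\leq i\leq p-1).\label{M}
\end{align}
\end{defin}

For $F=\Q$ the next proposition is classical, and for $F=\Q(\zeta)$ see \cite{Kolyvagin}. The general case is obtained by taking a norm.

\begin{prop}\label{congruences}
If $p$ is exceptional, then there is a Kummer--Mirimanoff solution in $\Fp$.
\end{prop}

\begin{proof}
Let $(x,y,z)$ be a solution in the first case over a $p$-admissible field $F$ of degree $r$. The prime of $F$ above $p$ has residue field $\Fp$, in which $x+y+z=0$. Thus the six ratios $-y/x,\,-z/x,\dots$ reduce to the elements of an orbit $\Or(t)$, with $t\neq0,1$.

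Let $S$ be one of these ratios, say $-y/x$, and let $s$ be its reduction. The polynomial $f(T)=N_{F/\Q}(1-ST)$ has $p$-integral coefficients and is congruent to $(1-sT)^r$ modulo $p$. Put
\[
\eta_{s,a}=f(\zeta^a)/f(1)\qquad(1\leq a\leq p-1).
\]
We claim that the valuations of $\eta_{s,a}$ away from $p$ are multiples of $p$. Let $v$ be a discrete valuation, not above $p$, of a field factor of $F\otimes\Q(\zeta)$. If $v(S)<0$, the numbers $v(1-S\zeta^j)$, $0\leq j<p$, are all equal. If $v(S)\geq0$, at most one of them is nonzero, and their sum is $v(1-S^p)=p\,v(z/x)$. In both cases they are congruent to each other modulo $p$. The claim follows, because $\eta_{s,a}$ is the norm of $(1-S\zeta^a)/(1-S)$ from $F\otimes\Q(\zeta)$ to $\Q(\zeta)$.

All the tame symbols between such elements, or between such an element and a unit, are trivial. By Hilbert's product formula,
\[
(\eta_{s,a},\eta_{s',1})_p=1\quad\text{and}\quad(\eta_{s,a},\varepsilon)_p=1\quad(\varepsilon\in\Z[\zeta]^\times).
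\]
The $i$th logarithmic derivative of $f(z^a)/f(1)$ is congruent to $ra^i\gamma_i(s)$. By \eqref{Kummer}, the first equality says that $r^2\sum(-1)^ia^i\gamma_i(s)\gamma_{p-i}(s')=0$ for all $a$. The functions $a^i$, $1\leq i\leq p-1$, are linearly independent on $\Fp^\times$, and $p\nmid r$. This gives \eqref{M}.

Now let $b>1$ be a primitive root modulo $p$, let $g_b(z)=(1+z+\dots+z^{b-1})/b$, and take $\varepsilon=b\,g_b(\zeta)$. We have $\ell_j(g_b)=(-1)^j(b^j-1)B_j/j$. By Galois equivariance, $(\eta_{s,a},b)_p=(\eta_{s,1},b)_p^a$, so the factor $b$ affects only the coefficient of $a^1$. The coefficients of $a^i$ for $2\leq i\leq p-1$ give \eqref{K}.
\end{proof}

\subsection{The sixth roots of unity}
For rational solutions of \eqref{Fermat} this case was considered by Pollaczek. We treat it by a counting argument, in the manner of Carlitz's bound \cite{Carlitz} for the relative class number.

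\begin{prop}\label{sixth}
A Kummer--Mirimanoff solution satisfies $t^2-t+1\neq0$.
\end{prop}

\begin{proof}
Suppose not. Then $p\equiv1\pmod6$. Put $h=(p-1)/2$ and embed $\Z[\mu_{p-1}]$ in $\Z_p$. Let $\omega$ be the Teichm\"uller character, and identify $t$ with its lift, a primitive sixth root of unity. For each of the $h-1$ odd integers $i\in[3,p-2]$, either $B_{p-i}\equiv0$ or $\gamma_i(t)\equiv0$ modulo $p$. We count the two possibilities.

For an odd character $\chi$ modulo $p$ let
\[
T(\chi)=\sum_{j=1}^h\chi(j)=(2-\overline\chi(2))L(0,\chi)\neq0 .
\]
By orthogonality $\sum_\chi|T(\chi)|^2=h^2$. So the product of these $h$ numbers is a nonzero rational integer of absolute value at most $h^{h/2}$, and fewer than $h/2$ of them are divisible by $p$. On the other hand, for even $k\in[2,p-3]$,
\[
T(\omega^{k-1})\equiv\frac{B_k(1/2)-B_k}{k}=\frac{(2^{1-k}-2)B_k}{k}\pmod p .
\]
Hence $B_{p-i}\equiv0$ for at most $(h-1)/2$ of our indices.

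Next, $t^j+t^{p-j}=(1+t)\epsilon(j)$ with $\epsilon(j)\in\{0,\pm1\}$. For a nontrivial even character $\chi$ we therefore have
\[
\sum_{j=1}^{p-1}\chi(j)t^j=(1+t)U(\chi),\qquad U(\chi)=\sum_{j=1}^h\chi(j)\epsilon(j).
\]
Let $\chi_3$ be the nontrivial character modulo $3$, so that $t^j-t^{-j}=(t-t^{-1})(-1)^{j+1}\chi_3(j)$. Evaluating the Abel sum of $\sum_{j\geq1}\chi(j)(t^j-t^{-j})$ in two ways gives
\[
\frac{2(1+t)}{1-t}\,U(\chi)=(t-t^{-1})(1+2\chi(2))L(0,\chi\chi_3)\neq0 .
\]
Since $\sum_\chi|U(\chi)|^2\leq h^2$, the product of these $h-1$ numbers is a nonzero rational integer of absolute value at most $(h^2/(h-1))^{(h-1)/2}<p^{(h-1)/2}$. By \eqref{gamma}, $\gamma_i(t)\equiv0$ if and only if $p$ divides $U(\omega^{i-1})$. This happens for fewer than $(h-1)/2$ indices. The two counts add up to less than $h-1$, a contradiction.
\end{proof}

\section{The finite logarithm and its linear relations}\label{S3}
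In this section $t\in\Fp$ is a Kummer--Mirimanoff solution and $\Or=\Or(t)$, except in Definition \ref{systems}.

\subsection{The function $\Lambda$}
For $f\in\overline{\mathbb F}_p(z)$ regular at $z=1$ we put $\lambda(f)=(\theta^{p-2}f)(1)$. This linear form kills constants, and $\lambda(f(z^k))=k^{p-2}\lambda(f)$ for $k\in\Z$. Define
\[
\Lambda(\rho)=\lambda(H_\rho)\quad(\rho\in\overline{\mathbb F}_p^\times,\ \rho\neq1),\qquad\Lambda(1)=0 .
\]
For $\rho\neq 1$ this is the finite logarithm $\sum_{j=1}^{p-1}\rho^j/j$ divided by $1-\rho^p$.

\begin{lemma}\label{basic}
Let $k\geq1$ be prime to $p$. Then:
\begin{enumerate}
\item $\Lambda(\rho^{-1})=\Lambda(\rho)$;
\item $\sum_{\rho^k=s}\Lambda(\rho)=\Lambda(s)$ for all $s\neq0,1$;
\item $\sum_{\xi^k=1}\Lambda(\xi)=-q_p(k)$;
\item $\Lambda(s)=0$ for $s\in\Or$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two statements follow from $H_{1/\rho}(z)=1-H_\rho(1/z)$ and from
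\begin{equation}\label{dist}
\sum_{\rho^k=s}H_\rho(z)=kH_s(z^k).
\end{equation}
The sum in (3) is $\lambda(kH_1(z^k)-H_1(z))$. Computed in characteristic zero with $z=e^X$, this is $-(k^{p-1}-1)B_{p-1}/(p-1)$, and $pB_{p-1}\equiv-1\pmod p$. Finally $\Lambda(s)=-\gamma_{p-1}(s)$, which vanishes by \eqref{K} since $B_1=-1/2$.
\end{proof}

\begin{prop}\label{transfer}
Let $s,s'\in\Or\cup\{1\}$, not both equal to $1$, and let $n\geq1$ and $m$ be integers prime to $p$. Suppose that $\Lambda(\rho')=0$ whenever $s'\rho'^{\,m}=1$. Then
\begin{equation}\label{rel}
\sum_{\rho^n=s}\Lambda(\rho)\sum_{k=0}^{n-1}s'^{\,k}(\rho^{km}-1)=0 .
\end{equation}
\end{prop}

\begin{proof}
If $s\neq1$, then $\sum_{\rho^n=s}\Lambda(\rho)=0$ by Lemma \ref{basic}. In that case we may change the inner sum by any constant.

Case 1) Suppose $s'^{\,n}s^m\neq1$. The function $f(z)=\tilde H_s(z^n)\tilde H_{s'}(z^{-m})$ is regular at $0$, $1$ and $\infty$. Its two factors have simple poles and no pole in common. By \eqref{dist},
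\[
f=\text{const}+\frac1n\sum_{\rho^n=s,\ \rho\neq1}\tilde H_{s'}(\rho^m)H_\rho+\sum_{s'\rho'^{\,m}=1,\ \rho'\neq1}c_{\rho'}H_{\rho'}
\]
for some constants $c_{\rho'}$. By Lemma \ref{vanish} below, $\lambda(f)=0$. Hence $\sum_{\rho^n=s}\Lambda(\rho)\tilde H_{s'}(\rho^m)=0$. Now multiply by $1-s'^{\,n}s^m$ and use
\[
(1-s'^{\,n}s^m)H_{s'}(\rho^m)=\sum_{k=0}^{n-1}(s'\rho^m)^k .
\]
This gives \eqref{rel} exactly if $s=1$, and up to a constant in the inner sum if $s\neq1$.

Case 2) Suppose $s'^{\,n}s^m=1$. Then $\sum_k(s'\rho^m)^k=0$ unless $s'\rho^m=1$, in which case $\Lambda(\rho)=0$ by hypothesis. The constant $\sum_ks'^{\,k}$ is irrelevant if $s\neq1$. If $s=1$ it is zero, because $s'^{\,n}=1$ and $s'\neq1$.
\end{proof}

\begin{lemma}\label{vanish}
For $s,s'$ as above and integers $a,b$ prime to $p$ we have $\lambda(\tilde H_s(z^a)\tilde H_{s'}(z^b))=0$.
\end{lemma}

\begin{proof}
If $s,s'\in\Or$, Leibniz's rule expresses this value as a combination of the products $\gamma_i(s)\gamma_{p-i}(s')$, which vanish by \eqref{M}. Otherwise we may assume $s'=1$. Lift $s$ to $\Z$. The function then lies in the localization of $\Z[z]$ at $(p,z-1)$, and substituting $z=e^X$ we find the value
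\[
(p-2)!\sum_{i=2}^{p}\frac{\gamma_i(s)B_{p-i}\,a^{i-1}b^{p-i-1}}{(i-1)!\,(p-i)!}.
\]
Every term is zero modulo $p$, by \eqref{K} and \eqref{gamma}.
\end{proof}

\subsection{The systems $\SA_n$ and $\SB_n$}
For $n\geq2$ put
\[
\Ec_n=\{b\geq1:\ b<2n\}\cup\{b\geq1:\ b\text{ even},\ b<4n\}.
\]
This set contains the divisors of its elements.

\begin{defin}\label{systems}
Let $\mathbb F$ be a field, $t\in\mathbb F\setminus\{0,1\}$ and $n\geq2$.

A solution of $\SA_n(t)$ is a function $C:\Z\to\mathbb F$ which vanishes at the integers not prime to $n$, satisfies $C(j+n)=tC(j)$, and is such that
\begin{equation}\label{sysA}
\sum_{k=1}^{n-1}s^kC(km)=0
\end{equation}
for all the pairs $(s,m)$ with $s\in\Or(t)$ and $0<|m|<n$, or with $s=1$ and $|m|\in\Ec_n$.

A solution of $\SB_n(t)$ is a function $c:\Z/n\Z\to\mathbb F$, supported on the units, such that
\begin{equation}\label{sysB}
\sum_{k=1}^{n-1}s^kc(ka)=0\qquad\big(s\in\Or(t),\ a\in(\Z/n\Z)^\times\big).
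\end{equation}
\end{defin}

\begin{prop}\label{induction}
Let $N\geq2$ and $p>4N$. Suppose that $\SA_n(s)$ and $\SB_n(s)$ have only the zero solution for all $s\in\Or$ and $2\leq n\leq4N$. Then $q_p(b)\equiv0\pmod p$ for $1\leq b<2N$.
\end{prop}

\begin{proof}
Consider the statements
\[
\alpha(n):\ \Lambda(\rho)=0\text{ whenever }\rho^n\in\Or,\qquad
\beta(b):\ \Lambda(\xi)=0\text{ whenever }\xi^b=1 .
\]
Both $\alpha(1)$ and $\beta(1)$ hold. Let $2\leq n\leq N$ and assume $\alpha(a)$ for $a<n$. We will prove $\beta(b)$ for all $b\in\Ec_n$, and then $\alpha(n)$. By Lemma \ref{basic} (3) this is enough.

Let $b\in\Ec_n$, $b\geq2$, and assume $\beta$ for the proper divisors of $b$. The function
\[
c(j)=\sum_{\xi^b=1}\Lambda(\xi)(\xi^j-1)
\]
on $\Z/b\Z$ is even. If $c=0$, then $\beta(b)$ follows from the independence of characters. If a prime $g$ divides both $j$ and $b$, group the terms according to $\xi^g$. Lemma \ref{basic} (2) and $\beta(b/g)$ then give $c(j)=0$. By Proposition \ref{transfer},
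\begin{equation}\label{partial}
\sum_{k=1}^{b-1}s^kc(ka)=0\qquad(s\in\Or,\ 1\leq a\leq n-1).
\end{equation}
There are four cases.
\begin{itemize}
\item If $b=2$, then \eqref{partial} gives $c(1)=0$.
\item If $b$ is odd, then $(b-1)/2\leq n-1$. As $c$ is even, it is a solution of $\SB_b(t)$, so $c=0$.
\item If $b\equiv2\pmod4$ and $b>2$, every $b$th root of unity is $\pm\xi$ with $\xi^{b/2}=1$. For $\xi\neq1$ we have $\Lambda(-\xi)=\Lambda(\xi^2)-\Lambda(\xi)$. So $\beta(b)$ follows from $\beta(b/2)$ and $\beta(2)$.
\item If $4\mid b$, only the $\xi$ with $\xi^{b/2}=-1$ contribute to $c$, and the sum of $\Lambda$ over them is $\Lambda(-1)=0$. Thus $c(j+b/2)=-c(j)$. The equations \eqref{partial} are therefore preserved by $a\mapsto-a$ and by $a\mapsto a+b/2$. Since $b/4\leq n-1$, they hold for all units $a$, and again $c=0$.
\end{itemize}

Now let $s\in\Or$ and put $C(j)=\sum_{\rho^n=s}\Lambda(\rho)\rho^j$. Then $C(j+n)=sC(j)$. If a prime $g$ divides $j$ and $n$, grouping according to $\rho^g$ and using $\alpha(n/g)$ gives $C(j)=0$. By Proposition \ref{transfer} and what we have just proved, $C$ is a solution of $\SA_n(s)$. Hence $C=0$, and $\alpha(n)$ follows from Vandermonde's determinant.
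\end{proof}

\section{The linear systems in characteristic zero}\label{S4}

\subsection{The rank theorem}
The purpose of this section is to prove the following result.

\begin{thm}\label{rank}
Let $t\in\Qb\setminus\{0,1\}$ with $t^2-t+1\neq0$. For every $n\geq2$, the systems $\SA_n(t)$ and $\SB_n(t)$ have only the zero solution over $\Qb$.
\end{thm}

We begin with some preparations. The orbit $\Or(t)$ is determined by the invariant
\[
J=J(t)=\frac{(t^2-t+1)^3}{t^2(1-t)^2},
\]
and it has six elements unless $J$ is $0$ or $27/4$. Given an absolute value on $\Qb$, let $\Pc$ be the set of polynomials $1+c_1x+c_2x^2+\cdots$ with all $|c_k|\leq1$.

If $J$ is not an algebraic integer, there are a non-archimedean absolute value and an element $u\in\Or(t)$ with $|u|<1$. For such an absolute value, no member of $\Pc$ has a zero with $|x|<1$. This will be the easy case.

For the complex absolute value, no member of $\Pc$ has a zero with $|x|\leq1/2$. For several zeros we use the following standard consequence of Jensen's formula (cf. \cite{BBBP}).

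\begin{lemma}\label{Jensen}
If $P\in\Pc$ has distinct complex zeros $x_1,\dots,x_N$, then
\[
|x_1\cdots x_N|\geq r^N\sqrt{1-r^2}\qquad(0<r<1).
\]
In particular, $|x_1x_2|\geq\sqrt{4/27}>0.384$ and $|x_1x_2x_3|\geq3\sqrt3/16>0.3247$.
\end{lemma}

\begin{proof}
By Jensen's formula, $\prod r/|x_i|$ is at most the geometric mean of $|P|$ on $|x|=r$. This is bounded by the quadratic mean, hence by $(1-r^2)^{-1/2}$. For the last two inequalities take $r^2=2/3$ and $r^2=3/4$.
\end{proof}

For complex $t$, the orbit consists of the negatives of the ratios of three numbers with sum zero. Ordering these numbers by size, we can write
\[
\Or(t)=\{u^{\pm1},v^{\pm1},w^{\pm1}\},\qquad u+v=1,\quad u=-vw,\quad|u|\leq|v|\leq1 .
\]
Then $|w|\leq1$. If $t$ is real, then $|u|\leq1/2$. Put $A=|u|^2$, $B=|v|^2$ and $\sigma=uv$. We have $|uvw|=A$ and
\begin{equation}\label{J}
J=\frac{(1-\sigma)^3}{\sigma^2},\qquad|1-\sigma|^2=Q(A,B):=(1-A)(1-B)+(B-A)^2 .
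\end{equation}
Let $\sigma_0=0.430159\ldots$ be the real root of $(1-x)^3=x^2$. The next lemma is a form of Zagier's height inequality \cite{Zagier}.

\begin{lemma}\label{height}
Consider $d$ complex orbits, with invariants $J_i$ and $A_i$ as above. If $|J_1\cdots J_d|\geq1$, then $A_1\cdots A_d\leq\sigma_0^d$.
\end{lemma}

\begin{proof}
From $A\leq B\leq1$ we get $Q(A,B)\leq(1-A)^2$, and so $|J|\leq(1-A)^3/A^2$. The function $3\log(1-e^x)-2x$ is concave and decreasing for $x<0$, and it vanishes at $\log\sigma_0$. Apply this to the mean of the $\log A_i$.
\end{proof}

\subsection{The systems $\SA_n$}
\begin{proof}[Proof of Theorem \ref{rank} for $\SA_n(t)$]
If $J$ is not integral, choose a non-archimedean absolute value and $u$ as above. Otherwise $J$ is a nonzero algebraic integer, and we choose an embedding of $\Qb$ in $\C$ with $|J|\geq1$. By Lemma \ref{height},
\begin{equation}\label{small}
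|u|^2\leq\sigma_0<1/2,\qquad|u|^{8/3}<0.33,\qquad|u|^3<0.29 .
\end{equation}

Let $C$ be a nonzero solution. Since $j\mapsto C(-j)$ is a solution of $\SA_n(1/t)$, we may assume $|t|\leq1$. Choose $\tau$ with $\tau^n=t$. The function $c(j)=\tau^{-j}C(j)$ has period $n$. Let $m_0\in[1,n-1]$ be a point where $|c|$ is largest, and set
\[
P(x)=\frac1{c(m_0)}\sum_{k=1}^{n-1}c(km_0)x^{k-1}\in\Pc .
\]
For $m\equiv m_0\pmod n$ and any $s\neq 0$, equation \eqref{sysA} says exactly that $P(s\tau^m)=0$. In particular
\[
x_1=u\tau^{m_0}
\]
is a zero of $P$. In the non-archimedean case this is already a contradiction. In the complex case it shows that $|u|>1/2$, so that no element of $\Or(t)$ is real. Inverting $t$ at the outset if necessary, we may assume $t\in\{u,v,w\}$.

Case 1) Suppose $n$ is even. Then $c(km_0)=0$ for even $k$, so $P(x)=P_1(x^2)$ with $P_1\in\Pc$. But $|x_1^2|<1/2$, which is impossible.

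Case 2) Suppose $n$ is odd. Let $m$ be the even one of $m_0$ and $m_0+n$. Since $m+2n\in\Ec_n$, we obtain a second zero
\[
x_2=t^2\tau^m .
\]
If $t=u$, then $|x_2|<1/2$, which is impossible. So $\{v,w\}=\{t,t^*\}$, where $u=-tt^*$.

Apply \eqref{sysA} to the pairs $(t^*,m/2)$ and $(u,m/2-n)$. Since $C(km/2-kn)=t^{-k}C(km/2)$ and $C(0)=0$, we get
\[
\sum_{k=0}^{n-1}(\pm t^*)^kC(km/2)=0
\]
for both signs. Replacing $k$ by $k+n$ multiplies all the terms by the same constant, so the sums over $0\leq k<2n$ vanish too. Adding the two sums gives $\sum_{k=0}^{n-1}(t^*)^{2k}C(km)=0$. Thus we have a third zero
\[
x_3=(t^*)^2\tau^m .
\]
Now $|x_1x_2x_3|\leq|u|^3$. By \eqref{small} and Lemma \ref{Jensen}, two of these zeros coincide.

We cannot have $t^*=t$, since $v=w$ gives $v^2-v+1=0$. We cannot have $t^*=-t$, since then $v^2+v-1=0$ and $v$ is real. Hence $x_2\neq x_3$, and $u$ is different from $t^2$ and $(t^*)^2$. It follows that $m=m_0+n$, and that $u=t(t^*)^2$ or $u=t^3$. The first possibility gives $t^*=-1$, which is real. The second gives $t^*=-t^2$ and $x_1=x_2$. But then the two distinct zeros $x_1,x_3$ satisfy
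\[
|x_1x_3|\leq|t|^3|t|^5=|u|^{8/3}<0.33,
\]
contrary to Lemma \ref{Jensen}.
\end{proof}

\subsection{The systems $\SB_n$ and Fekete polynomials}
The space of solutions of $\SB_n(t)$ is stable under $(\Z/n\Z)^\times$. If it is nonzero, it contains a Dirichlet character. The rest of Theorem \ref{rank} is therefore the content of the next proposition.

\begin{prop}\label{Fekete}
Let $\chi$ be a Dirichlet character modulo $n\geq2$, not necessarily primitive. If
\[
P_\chi(x)=\sum_{k=1}^{n-1}\chi(k)x^{k-1}
\]
vanishes on $\Or(t)$, then $t^2-t+1=0$.
\end{prop}

\begin{proof}
Suppose $J\neq0$. For every absolute value $P_\chi$ belongs to $\Pc$, so $J$ is an algebraic integer. The hypothesis is preserved when an automorphism of $\Qb\subset\C$ is applied to both $\chi$ and $t$.

We first show that $J\in\Q(\chi)$. Let $J_1,\dots,J_d$ be the conjugates of $J$ over this field. Their product is a nonzero algebraic integer, so after applying an automorphism we may assume $|J_1\cdots J_d|\geq1$. The polynomial $P_\chi$ vanishes on the $d$ corresponding orbits, which are disjoint and have six elements each. Apply Lemma \ref{Jensen}, with $r^2=3/4$, to the $3d$ zeros $u_i,v_i,w_i$. By Lemma \ref{height},
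\[
\sigma_0^d\geq A_1\cdots A_d\geq\tfrac12(3/4)^{3d/2}.
\]
Since $\sigma_0(4/3)^{3/2}<0.67$, this forces $d=1$.

Thus $J$ lies in an abelian field, where complex conjugation commutes with all automorphisms. By Lemma \ref{Jensen}, every conjugate of $J$ has $A\geq0.3247$ and $AB\geq4/27$. So Lemma \ref{region} below applies to every conjugate. The algebraic integer $J\overline J$ has all its conjugates in $(0,2.6)$. By Kronecker's theorem its largest conjugate is $2+2\cos(2\pi/M)$ for some $M$. As $2+2\cos(2\pi/5)>2.6$, we find that $J\overline J$ is $1$ or $2$.

If $J\overline J=2$, all the conjugates of the algebraic integer $J+\overline J-2$ lie in $(0,1)$, which is impossible. If $J\overline J=1$, all the conjugates of $J+\overline J-1$ lie in $(-1,1]$, so this number is $0$ or $1$. Hence $J=1$ or $J=e^{\pm\pi i/3}$. These values are excluded in Lemma \ref{two} below.
\end{proof}

\begin{lemma}\label{region}
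Let $\kappa=0.3247$, and suppose that $A\geq\kappa$ and $AB\geq4/27$. Then $|J|^2<2.6$. If $|J|=1$ then $\re J>0$, and if $|J|^2=2$ then $\re J>1$.
\end{lemma}

\begin{proof}
By \eqref{J}, $|J|^2=Q(A,B)^3/(AB)^2$. Put $\phi(y)=Q(\kappa,y)^3/(\kappa y)^2$. We claim that
\[
|J|^2\leq\phi(y)\quad\text{for some }y\in[0.456,1]\text{ with }y\geq B .
\]
If $B\geq0.456$, take $y=B$ and note that $Q(A,B)$ decreases in $A$ for $A\leq B$. Otherwise take $y=AB/\kappa$, which lies in $[0.456,0.65]$. Then $1/2<A+B\leq\kappa+y$, because $(A-\kappa)(B-\kappa)\geq0$. The claim now follows from
\[
Q(A,B)=1-(A+B)+(A+B)^2-3AB .
\]

The inequality $\phi(y)<M$ says that the convex function $Q(\kappa,y)$ is less than the concave function $M^{1/3}(\kappa y)^{2/3}$. It holds on an interval as soon as it holds at the endpoints. Direct evaluation gives
\[
\phi(0.456)<2.596,\quad\phi(0.5)<1.9,\quad\phi(0.625)<0.99,\quad\phi(1)<0.91 .
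\]
So $|J|^2<2.6$. Moreover, $|J|=1$ implies $B<0.625$, and $|J|^2=2$ implies $B<0.5$.

Assume we are in one of these two cases, and put $\delta=B-A$. Then $\re v=(1+\delta)/2$, so
\[
\re\sigma=\frac{A+B-\delta^2}{2}\in(0,1),\qquad(\im\sigma)^2=\delta^2\Big(B-\frac{(1+\delta)^2}{4}\Big).
\]
Also $|\sigma|>0.384$ and $|1-\sigma|\geq|\sigma|^{2/3}>0.529$. Therefore
\[
|\arg J|\leq2\arcsin\frac{|\im\sigma|}{0.384}+3\arcsin\frac{|\im\sigma|}{0.529}.
\]
In the first case $\delta\leq0.301$. With $B$ replaced by $0.625$, the expression for $(\im\sigma)^2$ increases with $\delta$ on this range. This gives $|\im\sigma|<0.136$ and $|\arg J|<87^\circ$. In the second case $\delta\leq0.176$, and in the same way $|\im\sigma|<0.07$ and $|\arg J|<44^\circ$.
\end{proof}

\begin{lemma}\label{two}
If $J=1$ or $J=e^{\pm\pi i/3}$, then $P_\chi$ does not vanish on all of $\Or(t)$.
\end{lemma}

\begin{proof}
Suppose it does. Then the series
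\[
\Phi(x)=\sum_{k\geq1}\chi(k)x^{k-1}=\frac{P_\chi(x)}{1-x^n}
\]
vanishes at the points of $\Or(t)$ inside the unit disc. In both cases we will contradict the relation $\chi(6)=\chi(2)\chi(3)$.

Case 1) Suppose $J=1$. The orbit contains the roots $u,v$ of $x^2-x+\sigma_0$, which are complex conjugate. The real numbers $h_k=(u^k-v^k)/(u-v)$ satisfy $h_{k+1}=h_k-\sigma_0h_{k-1}$. We have $h_{-2}=-\sigma_0^{-2}$, $h_{-1}=-\sigma_0^{-1}$ and $h_0=0$. To four decimals, $h_1,\dots,h_9$ are
\[
1,\ 1,\ 0.5698,\ 0.1397,\ -0.1054,\ -0.1655,\ -0.1202,\ -0.0490,\ 0.0027 .
\]
The bound $|h_k|\leq\sigma_0^{k/2}/\sqrt{\sigma_0-1/4}$ gives $\sum_{k\geq10}|h_k|<0.101$. Hence $\sum_{k\geq1}|h_k|<3.26$. With $r_k=\re\chi(k)$, the equations $\Phi(u)=\Phi(v)=0$ imply
\[
\sigma_0^{-2}=-\sigma_0^{-1}r_2+\sum_{k\geq1}h_kr_{k+3},\qquad
\sigma_0^{-1}=\sum_{k\geq1}h_kr_{k+2}.
\]
Here $\sigma_0^{-1}=2.3247\ldots$ and $\sigma_0^{-2}=5.4043\ldots$ The first equation yields
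\[
\sigma_0^{-1}(1+r_2)+h_3(1-r_6)\leq3.26+\sigma_0^{-1}-\sigma_0^{-2}<0.19 .
\]
So $r_2<-0.91$ and $r_6>0.66$. Thus $\chi(2)$ is within $25^\circ$ of $-1$ and $\chi(6)$ is within $49^\circ$ of $1$, which implies $r_3<0$. The second equation then gives $\sigma_0^{-1}<2.26$, which is false.

Case 2) Suppose $J=e^{\pm\pi i/3}$. By complex conjugation we may assume $J=-\varrho$, where $\varrho=e^{2\pi i/3}$. Let $v=0.62174\ldots-0.44059\ldots i$ be the smaller root of $\varrho v^2+v-1=0$. One checks that $J(v)=-\varrho$, so the orbit contains $v$, $u=\varrho v^2$ and $w=-\varrho v$. These points lie inside the circle $|x|=r$, where $r^2=3/4$. Consider the Blaschke product
\[
G(x)=\prod_{s\in\{u,v,w\}}\frac{1-x/s}{1-\overline sx/r^2}=\sum_{k\geq0}b_kx^k .
\]
On the circle, $|G|^2$ has the constant value $r^6/|v|^8>3.7$. The quotient $\Phi/G$ is holomorphic on the closed disc and equals $1$ at the origin. So the mean of $\Phi\overline G$ on the circle is $|G|^2$, and by Parseval's identity
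\[
\sum_{k\geq1}\epsilon_k^2r^{2k}\leq\frac1{1-r^2}-|G|^2<0.3,\qquad\text{where }\epsilon_k=|\chi(k+1)-b_k| .
\]
Expanding $G$ we find, to three decimals,
\begin{gather*}
b_1=-0.832+0.253i,\quad b_2=0.718+0.697i,\quad b_3=0.679+0.251i,\\
b_4=0.637-0.905i,\quad b_5=1.098-0.771i .
\end{gather*}
Thus $|b_1|<1$ and $|b_5-b_1b_2|>1.8$. However, $\chi(6)=\chi(2)\chi(3)$ and the Cauchy--Schwarz inequality give
\[
|b_5-b_1b_2|\leq\epsilon_1+\epsilon_2+\epsilon_5\leq\sqrt{0.3\,(r^{-2}+r^{-4}+r^{-10})}<1.5 .
\]
This contradiction proves the lemma, and with it Theorem \ref{rank}.
\end{proof}

\section{Generalized Wieferich criteria}\label{S5}

\subsection{Reduction modulo $p$}
Put $D(t)=t(1-t)(t^2-t+1)$.

\begin{prop}\label{resultant}
For each $n\geq2$ there is a computable nonzero integer $R_n$, with $\log|R_n|=O(n^4)$, which has the following property. If $p\nmid R_n$ and $t\in\Fp$ satisfies $D(t)\neq0$, then $\SA_n(t)$ and $\SB_n(t)$ have only the zero solution over $\overline{\mathbb F}_p$.
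\end{prop}

\begin{proof}
It is enough to find such an integer for each of the two systems and to multiply them. Take as unknowns the values at the integers in $[1,n-1]$ prime to $n$, and regard $t$ as a variable. The matrix has $O(n)$ rows. Each entry is a sum of at most $n$ terms $\pm t^i(1-t)^j$ with $i,j=O(n)$. After we multiply the matrix by a power of $t(1-t)$ with exponent $O(n)$, its maximal minors lie in $\Z[t]$. There are $e^{O(n)}$ of them, with degree $O(n^2)$ and coefficients of size $e^{O(n^2)}$.

From each nonzero minor remove all the factors $t$, $1-t$ and $t^2-t+1$. Call the resulting polynomials $\Delta_1,\Delta_2,\ldots\in\Z[t]$. By Mignotte's bound for the factors of a polynomial, their coefficients still have size $e^{O(n^2)}$. By Theorem \ref{rank}, this list is not empty and the $\Delta_i$ have no common root in $\Qb$.

If $\Delta_1$ is constant, take $R=\Delta_1$. Otherwise, the product of the linear forms $\sum_ie_i\Delta_i(x)$, over the roots $x$ of $\Delta_1$, is a nonzero polynomial in the $e_i$ of degree at most $\deg\Delta_1$. So there are integers $0\leq e_i\leq\deg\Delta_1$ such that $\Delta=\sum e_i\Delta_i$ has no root in common with $\Delta_1$. Let $R$ be the resultant of $\Delta_1$ and $\Delta$. Hadamard's inequality for the Sylvester matrix gives $\log|R|=O(n^4)$.

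In both cases $R$ is a nonzero integer in the ideal of $\Z[t]$ generated by the $\Delta_i$. If the rank drops at some $t\in\Fp$ with $D(t)\neq0$, then all the $\Delta_i$ vanish at $t$, and so $p\mid R$.
\end{proof}

\begin{thm}\label{criterion}
Let $N\geq2$, and let $p>4N$ be a prime which does not divide $R_2R_3\cdots R_{4N}$. If there is a Kummer--Mirimanoff solution in $\Fp$, then $b^{p-1}\equiv1\pmod{p^2}$ for all $1\leq b<2N$.
\end{thm}

\begin{proof}
By Proposition \ref{sixth}, $D$ does not vanish at any point of the orbit of the solution. Now apply Propositions \ref{resultant} and \ref{induction}.
\end{proof}

\begin{coro}\label{bases}
There is an absolute constant $c>0$ such that every exceptional prime $p$ satisfies $b^{p-1}\equiv1\pmod{p^2}$ for $1\leq b\leq c(\log p)^{1/4}$.
\end{coro}

\begin{proof}
Let $2\leq b\leq c(\log p)^{1/4}$. If $c$ is small enough, then $p>4b$ and $|R_n|<p$ for all $n\leq4b$. Apply Proposition \ref{congruences} and Theorem \ref{criterion} with $N=b$.
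\end{proof}

\subsection{The exceptional exponents}
We will use the following theorem of Lenstra \cite{Lenstra}: for every odd prime $p$ there is a prime $b<4(\log p)^2$ such that $b^{p-1}\not\equiv1\pmod{p^2}$.

\begin{thm}\label{main}
The number of primes $p\leq X$ for which there is a Kummer--Mirimanoff solution in $\Fp$ is $O((\log X)^9)$. For every other prime $p\geq5$, equation \eqref{Fermat} has no solution in the first case over any $p$-admissible field, and in particular none over $\Q(\zeta_p)$.
\end{thm}

\begin{proof}
Let $X$ be large and $N=\lceil2(\log X)^2\rceil$. Suppose that $p\in(\sqrt X,X]$ admits a Kummer--Mirimanoff solution. Then $p>4N$, and by Lenstra's theorem the conclusion of Theorem \ref{criterion} is false. Hence $p$ divides $R_2\cdots R_{4N}$. This is a nonzero integer whose absolute value has logarithm $O(N^5)=O((\log X)^{10})$. It therefore has $O((\log X)^9)$ prime factors larger than $\sqrt X$. Summing this estimate over $X,X^{1/2},X^{1/4},\dots$ proves the first statement. The second is Proposition \ref{congruences}.
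\end{proof}

\begin{remark}\label{sharp}
Both conditions on the field are needed. The three cube roots of unity give a solution in the first case over $\Q(\sqrt{-3})$, where $p$ is unramified. For the other condition, let $k$ be the least positive integer with $k^p\not\equiv k\pmod{p^2}$, so that $2\leq k\leq p-1$. Put $a=1+(k-1)^p$. Then $a\equiv k\pmod{p^2}$, and $(x+a)^p-a$ is an Eisenstein polynomial. So $p$ is totally ramified in the field $\Q(a^{1/p})$ of degree $p$, over which $(1,\,k-1,\,-a^{1/p})$ is a solution in the first case.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bachmann} H. Bachmann, \emph{There are infinitely many non-Wolstenholme and non-Wieferich primes}, arXiv:2612.09531.

\bibitem{BBBP} F. Beaucoup, P. Borwein, D. W. Boyd and C. Pinner, \emph{Multiple roots of $[-1,1]$ power series}, J. London Math. Soc. (2) \textbf{57} (1998), 135--147.

\bibitem{Carlitz} L. Carlitz, \emph{A generalization of Maillet's determinant and a bound for the first factor of the class number}, Proc. Amer. Math. Soc. \textbf{12} (1961), 256--261.

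\bibitem{Florez} J. Fl\'orez, \emph{Explicit reciprocity laws for higher local fields}, arXiv:1705.10433.

\bibitem{GM} A. Granville and M. B. Monagan, \emph{The first case of Fermat's last theorem is true for all prime exponents up to $714{,}591{,}416{,}091{,}389$}, Trans. Amer. Math. Soc. \textbf{306} (1988), 329--359.

\bibitem{Hasse} H. Hasse, \emph{Bericht \"uber neuere Untersuchungen und Probleme aus der Theorie der algebraischen Zahlk\"orper. Teil II: Reziprozit\"atsgesetz}, Teubner, 1930.

\bibitem{Iwasawa} K. Iwasawa, \emph{On explicit formulas for the norm residue symbol}, J. Math. Soc. Japan \textbf{20} (1968), 151--165.

\bibitem{Kolyvagin} V. A. Kolyvagin, \emph{On the first case of the Fermat theorem for cyclotomic fields}, Izv. Math. \textbf{63} (1999), 983--994.

\bibitem{Lenstra} H. W. Lenstra, Jr., \emph{Miller's primality test}, Inform. Process. Lett. \textbf{8} (1979), 86--88.

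\bibitem{Ogarko} Ogarko, \emph{More than one third of primes are non-Wieferich}, arXiv:2612.36233.

\bibitem{Ribenboim} P. Ribenboim, \emph{13 Lectures on Fermat's Last Theorem}, Springer, 1979.

\bibitem{Vostokov} S. V. Vostokov, \emph{Explicit formulas for the Hilbert symbol}, in: Invitation to Higher Local Fields, Geom. Topol. Monogr. \textbf{3} (2000), 81--89.

\bibitem{Wiles} A. Wiles, \emph{Modular elliptic curves and Fermat's Last Theorem}, Ann. of Math. (2) \textbf{141} (1995), 443--551.

\bibitem{Zagier} D. Zagier, \emph{Algebraic numbers close to both $0$ and $1$}, Math. Comp. \textbf{61} (1993), 485--491.

\end{thebibliography}

\end{document}
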